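\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}\def\B{{\mathbb B}}\def\E{{\mathcal E}}
\def\dv{\operatorname{div}}\def\ord{\operatorname{ord}}\def\age{\operatorname{age}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title{The Kodaira dimension of Eisenstein ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient of the complex $n$-ball by the Eisenstein--Picard
modular group is uniruled for $n\le 13$ and of general type for every $n\geq 14$,
with the possible exception of $n=16$.
\end{abstract}
\maketitle

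\section*{Introduction}
The moduli spaces of K3 surfaces with a purely non-symplectic automorphism of order
at least three are arithmetic ball quotients \cite{DK}. The known descriptions of
them use equations with freely varying coefficients: see Artebani, Comparin and
Vald\'es \cite{ACV} for order nine and \cite{AS,MOT} for order three. These
quotients have dimension at most $9$, and cubic threefolds give a unirational one
of dimension $10$ \cite{ACT2,LS}. It is natural to ask in which dimension
descriptions of this kind have to stop.

We study this question for the standard series of lattices attached to
automorphisms of order three. Let $\E=\Z[e^{2\pi i/3}]$ and let
$\Lambda=I_{n,1}$ be $\E^{n+1}$ with the Hermitian form
$\la x,y\ra=-x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n$. Let $\B^n$ be the ball of
negative lines in $\Lambda\otimes_\E\C$ and put
\[
S_n=PU(\Lambda)\backslash\B^n .
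\]
The variety $S_4$ is the moduli space of stable cubic surfaces \cite{ACT1}, and
$I_{6,1}$ is the lattice of the K3 surfaces with an order three automorphism whose
fixed locus consists of three points \cite{AS}.

\begin{theorem}\label{main}
Let $n\geq2$.
\begin{enumerate}
\item If $n\leq 13$, then $S_n$ is uniruled.
\item If $n=14$, $n=15$ or $n\geq17$, then $S_n$ is of general type.
\end{enumerate}
\end{theorem}

Thus the Kodaira dimension jumps from $-\infty$ to its maximum between $n=13$ and
$n=14$. We have not been able to decide the case $n=16$, see Example \ref{sixteen}.

Quotients by neat lattices with cusps are of general type for $n\geq4$ \cite{BT}.
The difficulty for groups containing reflections is the branch divisor. For such
groups, Maeda found uniruled examples of small dimension \cite{Mae}, and Horinaga,
Maeda and Yamauchi obtained general type results for certain series in large even
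dimension \cite{HMY}; the orthogonal case is treated in \cite{GHS,Ma}.

Our dimension counts follow Gritsenko, Hulek and Sankaran \cite{GHS}, the proof of
uniruledness adapts an idea of Gritsenko and Hulek \cite{GH}, and the study of
singularities follows Tai \cite{Ta} and Behrens \cite{Be}. Dimension counts alone
fail near the threshold. There we evaluate the Kudla--Millson series \cite{KM} at
the elliptic point of $\Gamma_0(3)$. Its leading Taylor coefficient turns out to
be a semipositive form, and the residue theorem expresses the class of this form in
terms of the branch divisor. The construction is related to Kazhdan's holomorphic
$1$-forms on ball quotients \cite{Ka}.

\section{Preliminaries}

\subsection{Modular forms and cusps}
We put $\Gamma=PU(\Lambda)$, $\sigma=2\pi/\sqrt3$ and
$dd^c=\frac{i}{2\pi}\partial\bar\partial$. The \emph{norm} of a vector $v$ is
$\la v,v\ra$. Given $p\in\B^n$ we write $v=v_++v_-$ with $v_+\in p^\perp$ and
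$v_-\in p$, and we set $|v_\pm|^2=\pm\la v_\pm,v_\pm\ra$. Every unimodular
$\E$-lattice of signature $(n,1)$ is isometric to $I_{n,1}$ \cite{Al}.

For $m\geq1$ let $H_m$ be the divisor $\sum v^\perp$ on $\B^n$, where $v$ runs over
the vectors of $\Lambda$ of norm $m$ up to units. The group $\Gamma$ contains a
reflection of order $6$ in each component of $H_1$, and one of order $2$ in each
component of $H_2$.

Let $\lambda$ be the tautological line bundle on $\B^n$. A (meromorphic)
\emph{modular form} of weight $k$ is a $U(\Lambda)$-invariant (meromorphic) section
of $\lambda^k$, that is, an invariant function of degree $-k$ on the cone of
negative vectors. By Koecher's principle, holomorphic modular forms are holomorphic
at the cusps and vanish if $k<0$. For $6\mid m$, the forms of weight $(n+1)m$ are
the invariant $m$-canonical forms on $\B^n$.

Let $e\in\Lambda$ be primitive and isotropic. Choose an isotropic $f\in\Lambda$
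with $\la e,f\ra=1$, and let $N=\{e,f\}^\perp$, a positive definite unimodular
lattice. The points of $\B^n$ are the lines spanned by $f+z+se$, with $z\in N_\C$
and $2\operatorname{Re}s+|z|^2<0$. The central translations in the stabilizer of
$e$ are generated by $s\mapsto s+\sqrt{-3}$. We put
\begin{equation}\label{cusp}
t=\exp(\sigma s),\qquad u=\log|t|^2+\sigma|z|^2=-\sigma/|e_-|^2 .
\end{equation}
Near this cusp, the toroidal compactification $\overline S_n$ is locally a finite
quotient of the $(t,z)$-space. The form $dd^cu$ defines a polarization of $N_\C/N$,
of degree $\la v,v\ra$ on the elliptic curve $\C v/\E v$ for primitive $v\in N$.

We fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index and put
$X=\Gamma'\backslash\B^n$. Its toroidal compactification $\overline X$ is smooth and
projective, and the boundary is a disjoint union of abelian varieties $A_i$ with
ample conormal bundles $C_i$. We write $\delta=\sum\nu_iA_i$ for the divisor locally
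defined by $t$, and we keep the notation $H_m$ for the induced divisors on
$\overline X$. The bundle $\lambda$ extends to a nef and big line bundle which is
trivial on the boundary. For a divisor $B$ we define
$\deg B=(B\cdot\lambda^{n-1})/\lambda^n$.

Let $w\in\Q$ and let $B$ be a rational combination of the $H_m$. We call
$w\lambda-B$ \emph{semipositive} if its class in $H^2(X,\R)$ is represented by a
closed semipositive $(1,1)$-form, possibly zero.

\begin{lemma}\label{pos}
If $w\lambda-B$ is semipositive, then $w\geq\deg B$. Moreover, for every rational
$\varepsilon>0$ there are $m>0$ and a nonzero meromorphic modular form $F$ of weight
$(w+\varepsilon)m$ with $\dv F\geq mB$ on $\B^n$.
\end{lemma}

\begin{proof}
Let $\beta$ be the semipositive form. The form $\omega=dd^c(u+\exp(u/\nu_i))$
extends to a K\"ahler form near $A_i$. For $r\ll0$ put
\[
I(r)=\int_{u=r}\beta\wedge d^cu\wedge(dd^cu)^{n-2}.
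\]
This is non-negative, because $\beta$ and $dd^cu$ are semipositive. By Stokes'
theorem,
\[
\int_{r'<u<r}\beta\wedge\omega^{n-1}
=\Big[(1+\nu_i^{-1}\exp(x/\nu_i))^{n-1}I(x)\Big]_{x=r'}^{x=r}\leq 2^{n-1}I(r).
\]
Hence $\beta$ has finite mass on $\overline X$. By the Skoda--El Mir theorem
\cite[III.2]{De} it extends to a closed positive current.

The kernel of $H^2(\overline X,\R)\to H^2(X,\R)$ is spanned by the $A_i$, so
$w\lambda-B+c\delta$ is pseudoeffective for $c\gg0$. Intersecting with
$\lambda^{n-1}$ gives the first claim. The divisor
$(w+\varepsilon)\lambda-B+c\delta$ is big, and the product of the
$\Gamma/\Gamma'$-translates of a nonzero section of a suitable multiple is the
required $F$.
\end{proof}

\subsection{Volumes}
We put $E_n=\sigma^{n+1}/(6\cdot n!)$. Both $E_n$ and $2^nE_n$ decrease for
$n\geq7$. Rounded values are given in Table \ref{values}.

\begin{table}[h]
\begin{tabular}{c|ccccc}
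$n$&14&15&16&17&18\\ \hline
$10^6E_n$&474&115&26.0&5.55&1.12\\
$2^nE_n$&7.765&3.756&1.703&0.727&0.293
\end{tabular}
\vspace{0.2cm}
\caption{Approximate degrees of $H_1$ and $H_2$}\label{values}
\end{table}

The divisors $H_m$ and their degrees are defined in the same way for any integral
$\E$-lattice of signature $(n,1)$.

\begin{lemma}\label{vol}
Let $n\geq14$ and let $L$ be an integral $\E$-lattice of signature $(n,1)$ and
determinant $-d$, with $d\in\{1,2\}$. Then
\[
0.998\,m^nE_n/d\ \leq\ \deg H_m\ \leq\ 1.002\,m^nE_n/d .
\]
For $L=\Lambda$ we also have
$\sum_i\nu_i^nC_i^{n-1}\leq1.002\,\sigma^nE_n\,\lambda^n$.
\end{lemma}

\begin{proof}
We use Siegel's mean value formula \cite{We}, which holds for the individual lattice
$L$ by strong approximation. For $m\geq0$ it says that the average over $p\in X$ of
\[
\#\{0\neq v\in L:\ \la v,v\ra=m,\ |v_-|^2<c\}
\]
is the product of the singular integral
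\[
\frac1d\Big(\frac2{\sqrt3}\Big)^{n+1}\int_0^c\frac{\pi^{n+1}(m+x)^{n-1}}{(n-1)!}\,dx
=\frac{6E_n}{d}\big((m+c)^n-m^n\big)
\]
and the singular series
\[
\mathfrak S=\sum_{k\geq1}k^{-2(n+1)}\sum_{j\in(\Z/k)^\times}\ \sum_{v\in L/kL}
\exp\big(2\pi ij(\la v,v\ra-m)/k\big).
\]
The bilinear form $2\operatorname{Re}\la\,,\ra$ has discriminant $3^{n+1}d^2$, so the
inner Gauss sum has modulus at most $d\,k^{n+1}\gcd(k,3)^{(n+1)/2}$. Therefore
\[
|\mathfrak S-1|\leq2\sum_{k\geq2}\varphi(k)k^{-15}\gcd(k,3)^{15/2}<0.002 .
\]

We now unfold the average, measuring volumes with powers of the Chern form of
$\lambda$. If $m>0$, the tube $|v_-|^2<c$ has volume $(1+c/m)^n-1$ per unit volume
of $v^\perp$. As there are six units, $\deg H_m=\mathfrak S\,m^nE_n/d$. Near a cusp
the Chern form is $-dd^c\log(-u)$. By \eqref{cusp} and Stokes' theorem, the horoball
$|e_-|^2<c$ modulo its stabilizer has volume $(c/\sigma)^n\nu_i^nC_i^{n-1}$, compare
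\cite{Hw}. The case $m=0$ now gives the last inequality.
\end{proof}

\subsection{The Kudla--Millson series}
Let $\tau=x+iy$ lie in the upper half plane and let $q=\exp(2\pi i\tau)$. We identify
the tangent space at $p$ with $p^\perp$, and $(1,1)$-forms with sesquilinear forms,
in such a way that the Chern form of $\lambda$ is $\xi\mapsto|\xi|^2$. Consider
\begin{equation}\label{km}
\Phi(\tau)(\xi)=\sum_{v\in\Lambda}\big(|\xi|^2-4\pi y|\la v,\xi\ra|^2\big)
\exp\big(2\pi i(\tau|v_+|^2-\bar\tau|v_-|^2)\big).
\end{equation}
By the theorem of Kudla and Millson \cite{KM}, this is a closed form on $X$, with class
\[
\phi(\tau)=\lambda-6\sum_{m\geq1}H_mq^m\ \in H^2(X,\C),
\]
and it is the zero component of a form of weight $n+1$ for the Weil representation
of the even lattice $(\Lambda,2\operatorname{Re}\la\,,\ra)$.

In particular $\phi$ is modular for $\Gamma_0(3)$ with character $\chi_{-3}^{n+1}$.
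The even lattice has signature $(2n,2)$ and dual $\Lambda/\sqrt{-3}$, and the sum
\eqref{km} over the dual equals $\Phi(\tau/3)$. So the inversion formula reads
$\Phi(-1/\tau)=i^{1-n}3^{-(n+1)/2}\tau^{n+1}\Phi(\tau/3)$, that is,
\begin{equation}\label{fricke}
\phi\big(-1/(3\tau)\big)=-(-i\sqrt3\,\tau)^{n+1}\phi(\tau).
\end{equation}

We will also use the classical forms
\[
\Theta=\sum_{v\in\E}q^{|v|^2}=1+6q+O(q^3),\qquad
\Delta=\eta(\tau)^6\eta(3\tau)^6=q-6q^2+9q^3+\cdots
\]
of level $3$ and weights $1$ and $6$. Under $\tau\mapsto-1/(3\tau)$ they are
multiplied by $-i\sqrt3\tau$ and by its sixth power respectively. The form $\Delta$
vanishes only at the cusps. Up to $\Gamma_0(3)$, the only zero of $\Theta$ is a
simple zero at the elliptic point $\rho=\frac12+\frac{i}{2\sqrt3}$.

\section{Proof of the main Theorem}

We begin with the divisor classes which govern the transition. Put
\[
w_n=15+3(13-n)(16-n),\qquad M_n=w_n\lambda-6(15-n)H_1-H_2 .
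\]

\begin{proposition}\label{rel}
The following hold in $H^2(X,\R)$.
\begin{enumerate}
\item $H_1=(8-n)\lambda$ for $n\leq7$.
\item $M_n=0$ for $n\leq13$.
\item $M_{14}=9\lambda-6H_1-H_2$ and $M_{15}=9\lambda-H_2$ are semipositive.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f_j=\Theta^{6j+1-n}\Delta^{-j}$, so that
\[
f_1=q^{-1}+6(8-n)+O(q),\qquad f_2=q^{-2}+6(15-n)q^{-1}+6w_n+O(q).
\]
By \eqref{fricke}, $f_j\phi\,dq/q$ is a vector valued meromorphic differential on
$X_0(3)$ which is invariant under the involution exchanging the two cusps. Its
residue at each cusp is $6((8-n)\lambda-H_1)$ for $j=1$ and $6M_n$ for $j=2$. The
only other possible pole is $\rho$, and it does not occur if $n\leq6j+1$. The
residue theorem gives (1) and (2).

For (3) we compute $\Phi$ near $\rho$. Fix $p\in\B^n$ and give $\Lambda\otimes_\Z\R$
the complex structure which is the usual one on $p^\perp$ and the conjugate one on
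$p$. Let $R$ be the positive Hermitian form for this structure with
\[
R(v,v)=\tfrac2{\sqrt3}\big(|v_+|^2+|v_-|^2\big).
\]
Then $\operatorname{Im}R=\frac2{\sqrt3}\operatorname{Im}\la\,,\ra$ is integral and
unimodular on $\Lambda$, and $\chi(v)=(-1)^{\la v,v\ra}$ is a semicharacter for it.
So $(R,\chi)$ defines a principal polarization. Up to a scalar there is a unique
nonzero entire function $\vartheta$ with
\[
\vartheta(z+v)=\chi(v)\exp\big(\pi R(z,v)+\tfrac\pi2R(v,v)\big)\vartheta(z),
\qquad v\in\Lambda .
\]
The series
$\sum_v\chi(v)\exp\pi\big(R(z,z')+R(z,v)-R(v,z')-\frac12R(v,v)\big)$
satisfies this functional equation in $z$ and is Hermitian symmetric. It is
therefore a multiple of $\vartheta(z)\overline{\vartheta(z')}$. Taking $z'=z$ and
rescaling $\vartheta$, we obtain
\begin{equation}\label{fourier}
P(z):=|\vartheta(z)|^2e^{-\pi R(z,z)}
=\sum_{v\in\Lambda}\chi(v)e^{-\frac\pi2R(v,v)}\,e^{\pi(R(z,v)-R(v,z))}.
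\end{equation}
(The constant of proportionality is positive, as one sees by integrating over the
torus.) The coefficient $\chi(v)e^{-\frac\pi2R(v,v)}$ is exactly the exponential
factor of \eqref{km} at $\tau=\rho$.

Multiplication by the unit $\epsilon=e^{\pi i/3}$ preserves $R$, $\chi$ and the
complex structure. Hence it multiplies $\vartheta$ by a sixth root of unity, which
does not depend on $p$ by continuity. For $p=(1:0:\dots:0)$ we have
$\vartheta=\vartheta_1(\bar z_0)\vartheta_1(z_1)\cdots\vartheta_1(z_n)$. Here the
theta function $\vartheta_1$ has a single simple zero on $\C/\E$, which is fixed by
$\epsilon$ and so is the origin. It follows that
$\vartheta(\epsilon z)=\epsilon^{n-1}\vartheta(z)$ for every $p$. Thus the Taylor
series of $\vartheta|_{p^\perp}$ only has terms of degree congruent to $n-1$ modulo $6$.

Let $\xi_1,\dots,\xi_n$ be an orthonormal basis of $p^\perp$, and let $\xi\in p^\perp$.
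On the $v$-th term of \eqref{fourier}, the operators $\partial_\xi\bar\partial_\xi$
and $\sum_k\partial_{\xi_k}\bar\partial_{\xi_k}$ act as multiplication by
$-\sigma^2|\la v,\xi\ra|^2$ and $-\sigma^2|v_+|^2$ respectively.

If $n=14$, then $\vartheta(0)=0$, and \eqref{km} gives
\[
\Phi(\rho)(\xi)=c\,|\partial_\xi\vartheta(0)|^2 .
\]
If $n=15$, then $P|_{p^\perp}$ vanishes to order at least four at $0$, so
$\Phi(\rho)=0$. In $\partial_\tau\Phi(\rho)$ only the term containing
$|\la v,\xi\ra|^2|v_+|^2$ survives, and
\[
\partial_\tau\Phi(\rho)(\xi)=c\sum_k|\partial_\xi\partial_{\xi_k}\vartheta(0)|^2 .
\]
In both formulas $c$ is a nonzero constant independent of $p$.

The function $f_2$ has a simple pole at $\rho$ if $n=14$ and a double pole if $n=15$.
By the residue theorem, $M_{14}$ is a multiple of $\phi(\rho)$ and $M_{15}$ is a
multiple of $\phi'(\rho)$. Since $M_n$ is real, either $M_n$ or $-M_n$ is
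semipositive. Lemma \ref{vol} gives $\deg(6(15-n)H_1+H_2)<8$ in both cases, so
Lemma \ref{pos} rules out $-M_n$.
\end{proof}

\begin{proposition}\label{big}
If $n\geq14$ and $n\neq16$, then $(n+1)\lambda-5H_1-H_2-\delta$ is big on $\overline X$.
\end{proposition}

\begin{proof}
Let $a>0$ be rational and let $m$ be large and divisible. We measure dimensions in
units of $h^0(am\lambda)\sim(am)^n\lambda^n/n!$.

Suppose that a section $F$ of $am\lambda$ vanishes to order at least $j$ along $H_k$,
with $k\in\{1,2\}$. For each component $v^\perp$, the restriction of
$F/\la\,\cdot\,,v\ra^j$ to $v^\perp$ is a holomorphic modular form of weight $am+j$ for
the stabilizer of $v$ in $\Gamma'$. These restrictions are all zero exactly when $F$
vanishes to order at least $j+1$. Summing over $0\le j<\mu m$, we see that vanishing
along $\mu mH_k$ imposes asymptotically at most
\begin{equation}\label{costH}
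\big((1+\mu/a)^n-1\big)\deg H_k
\end{equation}
conditions. Vanishing along $m\delta$ imposes at most
$\sum_i\sum_{j<m\nu_i}h^0(jC_i)$ conditions. By Lemma \ref{vol}, in our units this is
asymptotically at most
\begin{equation}\label{costD}
1.002\,E_n(\sigma/a)^n .
\end{equation}
Whenever these costs add up to less than $1$, the corresponding divisor is big. In
all cases below, \eqref{costD} is less than $0.001$.

\emph{Case $n\geq18$.} Take $a=n+1$. The cost of $5H_1$ is at most
$1.002\exp(5)E_n<0.001$. The cost of $H_2$ is at most
$1.002(\exp(1)-1)2^nE_n<0.51$.

\emph{Case $n=17$.} Take $a=18$. The cost of $5H_1$ is again less than $0.001$, but
for $H_2$ we must improve \eqref{costH}. If $v$ has norm $2$, the lattice
$L=v^\perp\cap\Lambda$ has signature $(16,1)$ and determinant $-2$. The restriction of
$F/\la\,\cdot\,,v\ra^j$ vanishes to order at least $j$ along the divisor $H_2$ of $L$,
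whose degree exceeds $0.84$ by Lemma \ref{vol}. It is thus a section of a line bundle
of degree at most $18m+j-0.84j\leq18.16m$.

On a smooth projective variety of dimension $16$ with $\lambda$ nef and big, every big
divisor $B$ satisfies $\operatorname{vol}(B)\leq(\deg B)^{16}\lambda^{16}$. This follows
from Fujita approximation and the Khovanskii--Teissier inequality
\cite[11.4.4, 1.6.1]{La}. The resulting asymptotic bound is uniform in $j$: divide the
range of $j/m$ into finitely many short intervals, and use on each of them the largest
weight and the smallest order of vanishing. Hence the cost of $H_2$ is at most
\[
17\cdot\frac{18.16^{16}}{18^{17}}\,\deg H_2<0.8 .
\]

\emph{Case $n=15$.} Take $a=6.9$. The cost of $5H_1$ is at most
$1.002\,(11.9/6.9)^{15}E_{15}<0.42$, so $6.9\lambda-5H_1-\delta$ is big. By
Proposition \ref{rel}, Lemma \ref{pos} and Koecher's principle, a multiple of
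$9.1\lambda-H_2$ is effective on $\overline X$. We add these two divisors.

\emph{Case $n=14$.} By \eqref{costD}, $5.9\lambda-\delta$ is big. As in the previous
case, a multiple of $9.1\lambda-6H_1-H_2$ is effective. We add these two divisors and $H_1$.
\end{proof}

We now turn to the singularities of $\overline S_n$. If a linear map $g$ has eigenvalues
$\exp(2\pi ia_k)$ with $0\leq a_k<1$, we call the $a_k$ its \emph{exponents} and put
$\age(g)=\sum a_k$.

\begin{lemma}\label{orbit}
Let $O$ be a Galois orbit of roots of unity over $\Q(\sqrt{-3})$ with $|O|\geq2$, and let
$\alpha$ be any root of unity. The exponents of the numbers $\beta/\alpha$, $\beta\in O$,
add up to at least $|O|/4$, and to at least $1$ if $|O|\geq3$.
\end{lemma}

\begin{proof}
The order of the elements of $O$ is divisible by $4$, by $9$, or by a prime $\ell\geq5$.
Accordingly, $O$ is a union of pairs $\pm\beta$, of cosets of $\mu_3$, or of blocks of at
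least $\ell-1$ elements in a coset of $\mu_\ell$. The average exponent on a block is at
least $\frac14$, $\frac13$ or $\frac{\ell-2}{2\ell}\geq\frac3{10}$ respectively. If
$|O|=3$, we are in the second case.
\end{proof}

\begin{lemma}\label{root}
Let $g\neq1$ be an isometry of finite order of a unimodular $\E$-lattice $L$. Assume that
$M=(L^g)^\perp$ is positive definite and that $\age(g)<1$, and let $b$ be the smallest
positive exponent of $g$. Then one of the following holds:
\begin{enumerate}
\item $M$ contains a vector of norm $1$ and $\age(g)+5b\geq1$;
\item $M$ contains a vector of norm $2$ and $\age(g)+b\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{orbit}, the exponents lie in $\frac16\Z$, except possibly for one pair
$(\frac1{12},\frac7{12})$. So $M$ has rank at most $5$, and $\age(g)+5b\geq1$ always holds.

The Hermitian dual $M^\vee$ is the orthogonal projection of $L$, hence
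$(1-g)M^\vee\subset M$. If $d=\det M$, it follows that $d^2=[M^\vee:M]$ divides
$|\det(1-g|_M)|^2$. If $d=1$, then $M$ has an orthonormal basis \cite{Fe} and (1) holds.
Otherwise the positive exponents are among the following:
\[
d=2:\ (\tfrac12),\ (\tfrac12,\tfrac16),\ (\tfrac12,\tfrac13),\ (\tfrac12,\tfrac16,\tfrac16);
\qquad d=3:\ (\tfrac13,\tfrac13),\ (\tfrac13,\tfrac13,\tfrac16).
\]
In rank one, (2) holds. The Hermite constants in real dimensions $4$ and $6$ \cite{CS}
bound the minimal norm of $M$ by $(3d/2)^{1/2}$ in rank two and by $(3d)^{1/3}$ in rank
three. This gives (1) in rank two when $d=2$. In the other three cases the minimal norm is
at most $2$ and $\age(g)+b=1$.
\end{proof}

\begin{proposition}\label{ext}
Let $n\geq7$ and $6\mid m$. Let $F$ be a modular form of weight $(n+1)m$ which vanishes along
$m(5H_1+H_2+\delta)$. Then the associated $m$-canonical form $\Omega$ is holomorphic on every
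smooth projective model of $S_n$.
\end{proposition}

\begin{proof}
Let $E$ be a prime divisor over $\overline S_n$. Near a general point of its center,
$\overline S_n$ is a finite quotient of a smooth chart, which lies either in $\B^n$ or in the
$(t,z)$-space of a cusp. Let $\widetilde E$ be a divisor over the chart lying above $E$, with
ramification index $r$, and write $\ord=\ord_{\widetilde E}$. Then
\[
\ord\Omega+m=r(\ord_E\Omega+m),
\]
so we have to show that $\ord\Omega+m\geq rm$. The form $\Omega$ is holomorphic on the chart,
which settles the case $r=1$.

Let $r>1$, and let $g$ be the generator of the inertia group which multiplies a local equation of
$\widetilde E$ by $\exp(2\pi i/r)$. It fixes the center of $\widetilde E$ pointwise. A holomorphic
eigenfunction of $g$ with exponent $a$ has order congruent to $ra$ modulo $r$, hence at least $ra$.

\emph{Interior points.} Let $z_k$ be linear eigencoordinates at a general point $p$ of the center.
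The form $\bigwedge dz_k/z_k$ has at most a simple pole along $\widetilde E$, so
\begin{equation}\label{rt}
\ord\Omega+m\geq\ord F+rm\age(g),
\end{equation}
where the age is taken on the tangent space. Lift $g$ to $U(\Lambda)$ and let $\alpha$ be its
eigenvalue on $p$. The tangent eigenvalues are the ratios $\beta/\alpha$, where $\beta$ runs over
the other $n$ eigenvalues.

If $\alpha$ has degree at least $3$ over $\Q(\sqrt{-3})$, the age is at least $1$ by
Lemma \ref{orbit}. If it has degree $2$, then $\alpha\in\mu_{12}$, and $-\alpha$ is an eigenvalue
of the same multiplicity, each occurrence contributing $\frac12$. If this multiplicity is one, the
remaining $n-1\geq6$ eigenvalues contribute at least $\frac1{12}$ on average, again by
Lemma \ref{orbit}. So the age is at least $1$ in these cases.

We may therefore assume that $\alpha=1$ and $\age(g)<1$. Let $v\in M$ be the vector given by
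Lemma \ref{root}. The equation of $v^\perp$ is a linear combination of coordinates with positive
exponents, so it has order at least $rb$. Thus $\ord F\geq5rmb$ if $v$ has norm $1$, and
$\ord F\geq rmb$ if $v$ has norm $2$. In both cases \eqref{rt} is at least $rm$.

\emph{Boundary points.} Here $\Omega$ is a constant multiple of $F\,(dt/t\wedge dz)^m$. Lift $g$ to
$U(\Lambda)$ so that $ge=e$, and let $\gamma$ be the induced isometry of $N\cong e^\perp/\E e$. The
element $g$ acts on $N_\C$ by an affine map with linear part $\gamma$ and translation part in $N$.
This map has a fixed point, so $\gamma\neq1$ and the translation part lies in $M=(N^\gamma)^\perp$.
Let $z_0$ be the unique fixed point in $M_\C$. Then
\begin{equation}\label{par}
g(f+z_0)=f+z_0+a\sqrt{-3}\,e
\end{equation}
with $a\in\R$. After composing with a central translation we have $0\leq a<1$, and $t$ times a
suitable unit is an eigenfunction with exponent $a$. As before,
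\begin{equation}\label{rt2}
\ord\Omega+m\geq\ord F+rm\age(\gamma),
\end{equation}
and we may assume that $\age(\gamma)<1$.

If $a=0$, then $g$ has finite order on $\Lambda$ and has the same positive exponents as $\gamma$.
The vector given by Lemma \ref{root} for $(\Lambda,g)$ is orthogonal to $e$, $f+z_0$ and $N^\gamma$.
The equation of its hyperplane is thus a linear combination of the coordinates of $z-z_0$ with
positive exponents, and we conclude as for interior points.

Let $a>0$. We first show that $t^{2m}$ divides $F$. By Lemma \ref{root}, $N$ contains a vector $v$
of norm $k\in\{1,2\}$. All vectors in $v+\E e$ have norm $k$, and their hyperplanes form the set
$\la z,v\ra\in\E$. Let $F_j(z)t^j$ be the leading term of $F$. On a general translate of
$\C v/\E v$, the theta function $F_j$ has $jk$ zeros, while these hyperplanes cut out $k^2$ points.
So $j\geq5m$ if $k=1$, and $2j\geq4m$ if $k=2$. This gives $\ord F\geq2rma$.

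By \eqref{rt2} it remains to check that $2a+\age(\gamma)\geq1$. Let $c\in\E$ be the value at $1$ of
the minimal polynomial of $\gamma|_M$. Then $cz_0\in M$, so $ca\sqrt{-3}\in\E$ by \eqref{par}. From
the exponents found in the proof of Lemma \ref{root}, up to a unit $c$ is $1$, $\sqrt{-3}$, $2$ or
$2\sqrt{-3}$. The first value would force $a=0$. For the other three, $(a,\age(\gamma))$ is bounded
below by $(\frac13,\frac13)$, $(\frac12,\frac12)$ and $(\frac16,\frac56)$ respectively, which
suffices.
\end{proof}

The next lemma is the key to the low dimensions.

\begin{lemma}\label{neg}
If $n\geq8$, there is no nonzero meromorphic modular form of negative weight whose poles are
contained in $H_1$.
\end{lemma}

\begin{proof}
Suppose that $F_n$ is such a form, of weight $k_n<0$. It is not holomorphic. Let $b_n>0$ be its
largest pole order, attained along $v^\perp$. The restriction $F_{n-1}$ of
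$F_n\la\,\cdot\,,v\ra^{b_n}$ to $v^\perp$ is a nonzero meromorphic modular form for
$v^\perp\cap\Lambda\cong I_{n-1,1}$, of weight $k_{n-1}=k_n-b_n$.

If the hyperplane of another vector $v'$ of norm $1$ meets $v^\perp$ in the ball, then
$|\la v,v'\ra|<1$, so $v'$ is orthogonal to $v$. Hence $F_{n-1}$ has poles only along the divisor
$H_1$ of $I_{n-1,1}$, of order $b_{n-1}\leq b_n$.

Repeating this, we reach a form $F_7$ of weight $k_7<-b_8\leq-b_7$. By Proposition \ref{rel}(1)
and Lemma \ref{pos}, there is a form $G$ on $\B^7$ of weight $(1+\varepsilon)m$ vanishing along
$mH_1$. For small $\varepsilon$, the nonzero form $F_7^mG^{b_7}$ is holomorphic of negative weight,
a contradiction.
\end{proof}

\begin{proof}[Proof of the main Theorem]
(1) Let $Y$ be a resolution of $\overline S_n$. By \cite{BDPP}, $Y$ is uniruled unless $K_Y$ is
pseudoeffective. In the latter case $K_Y+\varepsilon\lambda$ is big for every rational
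$\varepsilon>0$. Pulling back a section of a multiple to $\B^n$, we obtain a nonzero modular form
$F$ of weight $(n+1+\varepsilon)m$ with $\dv F\geq m(5H_1+H_2)$.

Let $n\leq7$. Proposition \ref{rel} gives
\begin{equation}\label{can}
(n+1)\lambda-5H_1-H_2=3(n-1)(n-14)\lambda .
\end{equation}
So $\deg(5H_1+H_2)>n+1+\varepsilon$ for small $\varepsilon$, and $F$ cannot exist.

Let $8\leq n\leq13$. We apply Lemma \ref{pos} to $-M_n=0$. After taking powers to match the values
of $m$, we find a nonzero meromorphic form $G$ of weight $(\varepsilon-w_n)m$ with
$\dv G\geq-m(6(15-n)H_1+H_2)$. The product $FG$ has poles only along $H_1$. Its weight is
$(n+1-w_n+2\varepsilon)m$, which is negative for small $\varepsilon$ because $w_n\geq15>n+1$. This
contradicts Lemma \ref{neg}.

(2) The divisor of Proposition \ref{big} is big and $\Gamma/\Gamma'$-equivariant. So, for
sufficiently divisible $m$, the dimension of the space of invariant sections of its $m$-th multiple
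grows like $m^n$. By Proposition \ref{ext} these sections are $m$-canonical forms on a smooth
projective model of $S_n$.
\end{proof}

\section{Examples}

\begin{example}[Cubic surfaces]
For $n=4$, Proposition \ref{rel} gives $H_1=4\lambda$ and $H_2=75\lambda$. These are the weights of
the two Borcherds products of Allcock and Freitag \cite{AF}, which vanish on the nodal cubic surfaces
and on those with an Eckardt point. By \eqref{can} the canonical class is $-90\lambda$.
\end{example}

\begin{example}[The transition]
The canonical class of $S_n$ pulls back to $(n+1)\lambda-5H_1-H_2$ on $X$. It equals $7H_1-\lambda$
for $n=13$, and $M_{14}+H_1+6\lambda$ for $n=14$. In the second case the cost \eqref{costH} of $H_2$
exceeds $11$, so Proposition \ref{rel}(3) cannot be replaced by that count.
\end{example}

\begin{example}[The remaining case]\label{sixteen}
For $n=16$, the refined count used for $n=17$ bounds the cost of $H_2$ by a number slightly larger
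than $1$. The class $M_{16}=15\lambda+6H_1-H_2$ contains $H_1$ with the wrong sign. So neither
argument determines the Kodaira dimension of $S_{16}$.
\end{example}

\section{Moduli}

Consider a family of smooth projective varieties with an automorphism of order three over a smooth
connected base $T$. Assume that a piece of its cohomology is a polarized variation of Hodge
structure with Hermitian lattice $I_{n,1}$, classified by $\B^n$ as in \cite{ACT1,DK}. The period map
$T\to S_n$ is then algebraic, by Borel's theorem.

\begin{corollary}
Let $n\geq14$ with $n\neq16$.
\begin{enumerate}
\item Every quotient of $\B^n$ by a subgroup of finite index in $PU(I_{n,1})$ is of general type.
\item If $T$ is unirational, the period map $T\to S_n$ is not dominant.
\end{enumerate}
\end{corollary}

\begin{proof}
A finite cover of a variety of general type is of general type, and a variety of general type of
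positive dimension is not unirational.
\end{proof}

In particular, in these dimensions no family of equations with freely varying coefficients, like those
in \cite{ACV,AS}, can describe the general point of $S_n$.

\end{document}
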